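\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\E}{\mathbb E}
\newcommand{\prst}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fL}{\mathfrak L}
\newcommand{\tu}{\tilde u}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

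\title[Unique ergodicity of a heat-conducting gas]{Unique ergodicity and mixing for a stochastically forced heat-conducting gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the full Navier--Stokes--Fourier system for the one-dimensional motion of a viscous, heat-conducting ideal gas between two walls through which heat can escape. A white-in-time force acts on the momentum only, and it may consist of just two Fourier modes. We prove that the stationary solution is unique in law, that the law of every strong solution approaches it faster than any power of time, and that time averages converge almost surely to the ensemble average. No smallness is required of the data or of the noise, and the viscosity and the adiabatic exponent are arbitrary. The proof rests on estimates that are uniform in time and insensitive to regions of low density, and on the fact that viscous heating transmits the noise to the pressure.
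\end{abstract}

\subjclass[2020]{60H15, 35R60, 76N10, 37A25}
\keywords{Compressible fluids, stochastic Navier--Stokes--Fourier system, invariant measure, degenerate noise, mixing}

\maketitle

\section{Introduction}

The statistical description of a randomly stirred fluid rests on two premises. The flow should possess a \emph{statistically steady state}, and this state should be \emph{unique and attracting}, so that it is observed in the long run whatever the initial data. For the two-dimensional incompressible Navier--Stokes equations both premises are theorems \cite{FM,KS}, even if the noise acts on only a few Fourier modes \cite{HM}.

For compressible fluids the literature deals with the first premise. Stationary solutions of the barotropic system were constructed in \cite{BFHM}. Once the temperature is taken into account, an insulated fluid has no stationary solution, because the noise keeps supplying energy \cite{BF}. Breit, Feireisl and Hofmanov\'a \cite{BFH} showed that stationary solutions of the Navier--Stokes--Fourier system do exist if heat may leave through the boundary. These constructions use compactness. They do not tell whether the stationary law is unique, whether other solutions converge to it, or whether time averages have a limit. The last question is the \emph{ergodic hypothesis}, see \cite{FFH,FLSY}.

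The lack of well-posedness in three dimensions is only part of the difficulty. In one dimension, Coti Zelati, Glatt-Holtz and Trivisa \cite{CGT} obtained an invariant measure for the isothermal equations and conjectured its uniqueness. Donatelli, Pescatore and Spirito \cite{DPS} recently proved existence for capillary fluids, and they too leave uniqueness open. We know of no earlier uniqueness or mixing theorem for the compressible Navier--Stokes--Fourier system with additive noise.

In this paper we establish both premises, and the ergodic hypothesis, for the plane motions of an energetically open ideal gas. The density $\vr$, the velocity $u$ and the temperature $\vt$ depend on $x\in(0,1)$ and satisfy
\begin{subequations}\label{NSF}
\begin{align}
\dd\vr+(\vr u)_x\dt&=0,\\
\dd(\vr u)+(\vr u^2+p)_x\dt&=\mu u_{xx}\dt+\vr\sum_{k=1}^Kf_k(x)\,\dd W_k,\\
\dd(\vr e)+\big[(\vr eu)_x-(\kappa(\vt)\vt_x)_x\big]\dt&=\big[\mu u_x^2-pu_x\big]\dt,
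\end{align}
\end{subequations}
where $p=R\vr\vt$, $e=c_v\vt$, and the $W_k$ are independent Brownian motions. The walls are at rest and exchange heat with surroundings of temperature $\Theta>0$:
\begin{equation}\label{BC}
u=0,\qquad-\kappa(\vt)\vt_x\,n=d\,\mathcal K(\vt)\quad\text{at }x=0,1,\qquad\mathcal K(\vt)=\int_\Theta^\vt\kappa(z)\,\dd z.
\end{equation}
Here $n$ is the outer normal and $d>0$. For $\kappa=\kappa_0+\kappa_1\vt^3$ this combines Newton's law of cooling with the Stefan--Boltzmann law. Our main result, Theorem \ref{main}, applies in particular to
\begin{equation}\label{two}
K=2,\qquad f_1=b_1\sin\pi x,\qquad f_2=b_2\sin2\pi x,\qquad b_1b_2\ne0.
\end{equation}
It is thus a counterpart of the theorem of Hairer and Mattingly \cite{HM} for a gas with full thermodynamics.

We keep the growth of $\kappa$ assumed in \cite{BFH}. In other respects the model differs: the motion is one-dimensional, $\mu$ and $\Theta$ are constant, the pressure has no radiative or cold part, and the cooling law is \eqref{BC}. We make no claim about weak solutions in three dimensions.

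There are three obstacles. The first is recurrence. Entropy production does not control the density, and an ideal gas has no cold pressure to resist compression. We show that after half a unit of time $\log\max\vr$ is bounded by the power $2/3$ of the ballistic free energy, whereas the dissipation controls the power $3/4$ of the remaining part of that energy. The gap between the two exponents gives all moments of $\max\vr$, uniformly in time.

The second obstacle is rarefaction. The formula \eqref{kaz} for the specific volume has a martingale in the exponent, and we obtain moments of $\log(1/\min\vr)$ only. A standard stability estimate has powers of $1/\min\vr$ in its Gronwall exponent and is useless for large times. We measure the difference of two temperatures in a dual norm that moves with the fluid. The resulting exponent has all moments, see Proposition \ref{stab}.

The third obstacle is degeneracy. The noise enters one of three equations, and the density is not smoothed. However, up to a compact operator, perturbations of the density are damped along particle paths at the rate $p/\mu$. Moreover, convection and viscous heating spread the two modes in \eqref{two} to all modes of the velocity and the pressure, see Proposition \ref{dense}. Hence the compact part of a small perturbation can be cancelled by a small shift of the noise.

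Several of our tools are due to others. The formula for the specific volume goes back to Kazhikhov and Shelukhin \cite{KaSh}, and the equation for the density gradient to Kanel' \cite{Ka}. See \cite{Kaw} for the deterministic theory with temperature-dependent conductivity. Saturation originates in \cite{AS}, and the use of non-adapted quadratic variation in \cite{MP}. Coupling through approximate controllability of the linearised equation was developed by Kuksin, Nersesyan and Shirikyan \cite{KNS}, and is used for equations without smoothing in \cite{CXZ}.

The closest work on the probabilistic side is that of Liu, Lu and Shi \cite{LLS}. They derive mixing of every polynomial order from a ``stable plus compact'' form of the equation for differences, a dense Malliavin range, and moments of the logarithm of the Lipschitz constant. Section \ref{sec:asy} is based on the same principle. Their criterion assumes a geometric Lyapunov inequality and a deterministic decay rate of the stable part. We have neither, so we give a direct proof.

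\section{Mathematical framework and the main result}

\subsection{Structural and constitutive assumptions}
We choose units in which the length, the total mass, $\mu$ and $c_v$ equal one. The constants $R,d,\Theta>0$ are arbitrary, and $\gamma=1+R$ is the adiabatic exponent. We assume that $\kappa\in C^\infty[0,\infty)$ and
\begin{equation}\label{kappa}
0<\underline\kappa(1+\vt^3)\le\kappa(\vt),\qquad\kappa(\vt)+|\kappa'(\vt)|\le\overline\kappa(1+\vt^3).
\end{equation}

\subsection{Stochastic forcing}
We assume $f_k\in C^\infty[0,1]$ and $f_k(0)=f_k(1)=0$. For pairs $(g,h)$ of smooth functions with $g(0)=g(1)=0$ put
\begin{equation}\label{bracket}
\mathsf L_f(g,h)=\big((fg)',\ fh'+\gamma f'h-2Rf'g'\big).
\end{equation}
One should think of $g$ as a velocity and of $h$ as a pressure. The term $2Rf'g'$ comes from viscous heating.

\begin{Definition}
Let $\mathcal S$ be the smallest vector space that contains all $(f_k,0)$ and is invariant under all $\mathsf L_{f_k}$. The noise is \emph{saturating} if $\mathcal S$ is dense in $L^2(0,1)^2$.
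\end{Definition}

\begin{Lemma}
If the span of the $f_k$ contains $\sin\pi x$ and $\sin2\pi x$, then the noise is saturating.
\end{Lemma}

\begin{proof}
Write $z=\cos\pi x$. As $\mathsf L_f$ is linear in $f$, the space $\mathcal S$ is invariant under $T_j=(j\pi)^{-1}\mathsf L_{\sin j\pi x}$, $j=1,2$. From $T_1(\sin\pi x,0)=(\sin2\pi x,-2\pi Rz^2)$ we get $(0,z^2)\in\mathcal S$. On pairs $(0,h)$ the operators act by
\[
T_1z^n=(n+\gamma)z^{n+1}-nz^{n-1},\qquad T_2z^n=(n+2\gamma)z^{n+2}-(n+\gamma)z^n.
\]
Thus $T_2z^2$ gives $(0,z^4)\in\mathcal S$. Since $T_1^2z^2-2$ is a combination of $z^2$ and $z^4$, also $(0,1)\in\mathcal S$. Applying $T_1$ repeatedly we obtain all $(0,z^n)$. The first component of $T_1(z^n\sin\pi x,0)$ is $((n+2)z^{n+1}-nz^{n-1})\sin\pi x$, and the second is a polynomial in $z$. By induction $\mathcal S$ contains all $(z^n\sin\pi x,0)$.
\end{proof}

\subsection{Strong \& stationary solutions}
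We work with the mass coordinate $y=\int_0^x\vr\in(0,1)$. Let $v=1/\vr$ and $\ell=\log v$, and let $X(t,y)=\int_0^yv$ be the position of a particle. Integrals without limits are taken over $y\in(0,1)$, and $\|\cdot\|$ is the corresponding $L^2$-norm. The Eulerian derivative and the Eulerian $L^2$-norm are
\[
g_x=g_y/v,\qquad\|g\|_v^2=\int g^2v.
\]
Since $\int v=1$, we have
\begin{equation}\label{elem}
\|g\|^2\le\|\vr\|_\infty\|g\|_v^2,\qquad\|g\|_v\le\|g\|_\infty,\qquad\operatorname{osc}g\le\|g_x\|_v,\qquad\|\ell\|_\infty\le\|\ell_y\|.
\end{equation}
With $p=R\vt/v$, $\sigma=u_x-p$, $w=\mathcal K(\vt)$ and $q=w_x$, problem \eqref{NSF}--\eqref{BC} becomes
\begin{equation}\label{lag}
\begin{gathered}
v_t=u_y,\qquad\dd u=\sigma_y\dt+\sum_kf_k(X)\,\dd W_k,\qquad\vt_t=\sigma u_y+q_y,\\
u|_{y=0,1}=0,\qquad(q-dw)|_{y=0}=(q+dw)|_{y=1}=0.
\end{gathered}
\end{equation}
In particular $\int q_y\chi=-\fa(w,\chi)$, where
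\begin{equation}\label{form}
\fa(\phi,\chi)=\int\frac{\phi_y\chi_y}v+d\sum_{y=0,1}\phi\chi,\qquad\|\phi\|_\infty^2\le C\fa(\phi,\phi).
\end{equation}
The phase space is
\[
\cX=\Big\{U=(\ell,u,\vt)\in H^1\times H^1_0\times H^1:\ \int e^\ell=1,\ \min\vt>0\Big\}.
\]
The norms of $H^1$, $C[0,1]$ and $L^2$ generate the same Borel sets in $\cX$. We define the ballistic free energy $H\ge0$ and the size $\Lambda$ of a state by
\begin{align*}
H&=\int\Big[\frac{u^2}2+\vt-\Theta-\Theta\log\frac\vt\Theta+R\Theta(v-1-\ell)\Big],\\
\Lambda&=e^{(1+H)^{2/3}}+\|\vr\|_\infty+\|1/\vt\|_\infty+\|\ell_y\|+\|u_x\|_v+\|\vt\|_{L^5}+\log(1+\|\vt_y\|).
\end{align*}
The sets $\{\Lambda\le S\}$ exhaust $\cX$. They are bounded in $H^1$ and compact for uniform convergence.

For a continuous path $\omega$ in $\R^K$ with $\omega(0)=0$ put $F(t,x)=\sum_k\omega_k(t)f_k(x)$. Let
\[
\mathcal Y_T=H^1(0,T;L^2)\cap L^2(0,T;H^2)\cap C([0,T];H^1).
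\]

\begin{Definition}
A \emph{strong solution} on $[0,T]$ driven by $\omega$ is an $H^1$-continuous curve $U$ in $\cX$ such that $\tu=u-F(t,X)$ and $\vt$ belong to $\mathcal Y_T$ and \eqref{lag} holds, with the momentum equation read as
\begin{equation}\label{path}
\tu_t=\sigma_y-F_x(t,X)\,u.
\end{equation}
A \emph{stationary solution} is a pair $(U,W)$, where $W$ is a Brownian motion independent of $U(0)$ and $U$ is a strong solution on $[0,\infty)$ driven by $W$, such that the law of $(U(s+\cdot),W(s+\cdot)-W(s))$ does not depend on $s\ge0$.
\end{Definition}

Since $X_t=u$, equation \eqref{path} with $\omega=W$ is the It\^o equation in \eqref{lag}.

\begin{Lemma}\label{local}
For every $S$ there is $T>0$ such that a unique strong solution exists on $[0,T]$ whenever $\Lambda(U_0)+\|\omega\|_\infty\le S$. On this set, $(U_0,\omega)\mapsto U$ is Lipschitz from $H^1\times C[0,T]$ to $C([0,T];H^1)$.
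\end{Lemma}

\begin{proof}
Let $a(t,y)$ be bounded above and below by positive constants, and let $T\le1$. The Dirichlet and Neumann problems for $\psi_t-a\psi_{yy}=G$ are uniquely solvable, and multiplication by $\psi_{yy}$ gives
\begin{equation}\label{maxreg}
\|\psi\|_{\mathcal Y_T}\le C\big(\|\psi(0)\|_{H^1}+\|G\|_{L^2L^2}\big).
\end{equation}
By interpolation, $\|\psi-\psi(0)\|_{L^\infty L^\infty}+\|\psi_y\|_{L^2L^\infty}\le CT^{1/4}\|\psi\|_{\mathcal Y_T}$.

Put $\tilde w=e^{-dX(1-X)}w$, so that the boundary condition becomes $\tilde w_y=0$. Given $\tu\in\mathcal Y_T$, the equation $X_t=\tu+F(t,X)$ determines $v=X_y\in C([0,T];H^1)$, with Lipschitz constant $O(T^{1/2})$ in $\tu$. The remaining equations have the form
\[
\tu_t-v^{-1}\tu_{yy}=G_1,\qquad\tilde w_t-\kappa(\vt)v^{-1}\tilde w_{yy}=G_2.
\]
Each term of $G_i$ is a smooth function of $(X,v,\tu,\tilde w,\omega)$ times at most two of the factors $\tu_y,\tilde w_y,v_y$, and $v_y$ occurs at most once. Freeze the leading coefficients at $t=0$ and move the error to the right. On a ball of $\mathcal Y_T^2$ the right-hand sides then have norm and Lipschitz constant $O(T^{1/4})$ in $L^2L^2$. The contraction principle with parameters applies.
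\end{proof}

We can now state the main result.

\begin{Theorem}\label{main}
Assume \eqref{kappa}. Below, $k\ge1$ is arbitrary, and $C$ and $a$ depend only on $k$ and the coefficients of the system.
\begin{itemize}
\item[(a)] For every $U_0\in\cX$ the strong solution driven by $W$ is almost surely global, and
\[
\E\Lambda(U(t))^k\le C\Big(1+\frac{\Lambda(U_0)^a}{1+t}\Big).
\]
The resulting Markov process has an invariant probability measure $\nu$ under which $\Lambda$ has all moments.
\end{itemize}
Suppose in addition that the noise is saturating, as it is for \eqref{two}.
\begin{itemize}
\item[(b)] The measure $\nu$ is the only invariant probability measure on $\cX$, and the stationary solution is unique in law. If $|\varphi|\le1$ and $|\varphi(U)-\varphi(\hat U)|\le\|U-\hat U\|_\infty$ on $\cX$, then
\[
\Big|\E\varphi(U(t))-\int_\cX\varphi\,\dd\nu\Big|\le C\Lambda(U_0)^a(1+t)^{-k}\qquad\text{for all }U_0\in\cX,\ t\ge0.
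\]
\item[(c)] For every $U_0\in\cX$, almost surely,
\[
\frac1T\int_0^T\varphi(U(t))\dt\to\int_\cX\varphi\,\dd\nu\qquad\text{as }T\to\infty
\]
for all bounded $\varphi$ that are continuous with respect to $\|\cdot\|_\infty$.
\end{itemize}
\end{Theorem}

The Eulerian fields $(\vr,u,\vt)$ depend continuously on $U$ in the uniform norm. Hence their laws and their empirical measures also converge weakly on $C[0,1]^3$. The proof occupies the rest of the paper and is completed in Section \ref{sec:end}.

\section{Uniform-in-time estimates}\label{sec:est}

In this section $\omega=W$ and the noise need not be saturating. Constants do not depend on $U_0$. We write
\[
Y_1=\|u_x\|_v^2,\qquad Y_2=\fa(w,w),\qquad E(s,t)=\exp\Big(-\int_s^tp\dt'\Big)\le1.
\]
Note that $E(s,t)$ is a function of $y$. After the substitution $u=\tu+F$, the quantities $H$, $Y_1$ and $\psi$ below are polynomials in $W$ with adapted, absolutely continuous coefficients. The finite-dimensional It\^o formula therefore suffices.

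\subsection{Free energy and specific volume}
Up to the maximal time of existence $T^*$,
\begin{equation}\label{Hbal}
\dd H+D\dt=\frac12\sum_k\|f_k(X)\|^2\dt+\dd\mathcal N,\qquad\dd\mathcal N=\sum_k\Big(\int uf_k(X)\Big)\dd W_k,
\end{equation}
where $\dd\langle\mathcal N\rangle\le CH\dt$ and
\[
D=\Theta\int\Big(\frac{u_x^2}\vt+\frac{\kappa(\vt)\vt_x^2}{\vt^2}\Big)v+d\sum_{y=0,1}w\Big(1-\frac\Theta\vt\Big).
\]
Each boundary term is non-negative and at least $c(\vt^4+\vt^{-1})-C$. We apply the oscillation bound in \eqref{elem} to $\vt^{3/2}$, $\log\vt$ and $u$, and use $Y_1\le C\|\vt\|_\infty D$. This gives
\begin{gather}
\|\vt\|_\infty^3+\|\log\vt\|_\infty^2+\|\vt_x\|_v^2\le C(1+D),\qquad\|u\|_\infty^2\le Y_1\le C(1+D)^{4/3},\label{coer}\\
H\le C(1+D)^{4/3}+R\Theta\log\|\vr\|_\infty.\label{coerH}
\end{gather}

Next let $\psi(t,y)=\int uX-\int_y^1u$, so that $|\psi|\le\|u\|$. Since $\int\sigma v=-R\int\vt$, the momentum equation yields
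\[
\dd\psi=(\sigma+P)\dt+\dd\mathcal M,\qquad P=\int(u^2+R\vt),
\]
\[
\dd\mathcal M=\sum_k\Big(\int f_k(X)X-\int_y^1f_k(X)\Big)\dd W_k.
\]
The integrand of $\mathcal M$ is bounded in $H^1$ by a constant. Solving $v_t=\sigma v+R\vt$ we obtain
\begin{equation}\label{kaz}
\begin{gathered}
v(t)=v(0)e^{\Gamma(0,t)}+R\int_0^t\vt(s)e^{\Gamma(s,t)}\,\dd s,\\
\Gamma(s,t):=\int_s^t\sigma\dt'=\big[\psi-\mathcal M\big]_s^t-\int_s^tP\dt'.
\end{gathered}
\end{equation}
Since $\ell_t=\sigma+p$, we also have
\begin{equation}\label{EGamma}
E(s,t)=v(s)\vr(t)e^{\Gamma(s,t)}.
\end{equation}

\subsection{Estimates on a unit time interval}
Let $Z=1+H+\int_0^tD\dt'$. By \eqref{Hbal}, the drift and the diffusion coefficients of $\sqrt Z$ are bounded by a constant. So is the integrand of
\[
\mathcal O_t=\sum_k\int_0^t(1+Y_1)^{-1/2}\Big(\int u_yf_k'(X)\Big)\dd W_k.
\]
The supremum over $[0,1]$ of a Hilbert space valued stochastic integral with bounded integrand has Gaussian tails \cite{KaSz}. Hence
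\[
G=1+\|W\|_{C^{1/4}[0,1]}+\sup_{t<1\wedge T^*}\big(|\sqrt{Z_t}-\sqrt{Z_0}|+\|\mathcal M_t\|_\infty+|\mathcal O_t|\big)
\]
satisfies
\begin{equation}\label{gauss}
\E e^{cG^2}\le C.
\end{equation}
Put $A=\sqrt{Z_0}+G$ and $B=\exp(A^{4/3})$. Then $Z\le A^2$ on $[0,1\wedge T^*)$.

For $z=(U_0,\omega)$ we measure the solution on $[0,1]$ by
\[
L(z)=\|\omega\|_{C^{1/4}[0,1]}+\sup_{t\le1}\Lambda(U(t))+\int_0^1\big(\|(u_x)_y\|^2+Y_2\big)\dt+\log\big(1+\|\vt_t\|_{L^2L^2}\big),
\]
with $L=\infty$ if it does not exist on $[0,1]$. Note that $B,\Lambda,L\ge2$, so constants can be absorbed in powers of these quantities.

\begin{Lemma}\label{unit}
Let $\Pi_0=B\|\vr(0)\|_\infty$, $\Pi_1=\Pi_0(1+\|\ell_y(0)\|)$ and $\Pi_2=\Pi_1(1+Y_1(0))$. Almost surely $T^*>1$, and
\begin{align}
\sup_{1/2\le t\le1}\|\vr(t)\|_\infty&\le B^C,\label{u1}\\
\|1/\vt(1)\|_\infty+\|\ell_y(1)-E(0,1)\ell_y(0)\|&\le\Pi_0^C,\label{u2}\\
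Y_1(1)&\le\Pi_1^C,\label{u3}\\
\|\vt(1)\|_{L^5}+\log(1+\|\vt_y(1)\|)&\le\Pi_2^C,\label{u4}\\
L(U_0,W)&\le(B\Lambda(U_0))^C.\label{u5}
\end{align}
\end{Lemma}

\begin{proof}
In Steps 1--5 we take $0\le s\le t<1\wedge T^*$.

\emph{Step 1: the density.} Let $t_0=A^{-2/3}/2$. Since $P\le CA^2$, we have $\Gamma(s,t)\ge-CA^{4/3}$ if $t-s\le t_0$. For $t\le t_0$ the first term in \eqref{kaz} gives $\vr(t)\le B^C\vr(0)$. For $t\ge t_0$, Jensen's inequality and \eqref{coer} give
\[
\frac1{t_0}\int_{t-t_0}^t\vt\dt'\ge\exp\Big(-\frac C{t_0}\int_{t-t_0}^t\sqrt{1+D}\dt'\Big)\ge\exp\big(-CA/\sqrt{t_0}\big)\ge B^{-C}.
\]
The second term in \eqref{kaz} then gives $\vr(t)\le B^C$. In either case $\vr\le\Pi_0^C$.

\emph{Step 2: the temperature from below.} We have $\sigma u_y=v\sigma(\sigma+p)\ge-R^2\vr\vt^2/4$. Define $\underline\vt(t)$ by
\[
\frac1{\underline\vt(t)}=\|1/\vt(s)\|_\infty+\frac1\Theta+\frac{R^2}4\int_s^t\|\vr\|_\infty\dt'.
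\]
Where $\vt<\underline\vt$ we have $(\underline\vt-\vt)_t\le-q_y$ and $w<0$. Testing with $(\underline\vt-\vt)_+$ shows that $\vt\ge\underline\vt$. Thus
\begin{equation}\label{s2}
\|1/\vt(t)\|_\infty\le\|1/\vt(s)\|_\infty+\Pi_0^C.
\end{equation}

\emph{Step 3: the density gradient.} From $\ell_t=u_x$, \eqref{path} and $p_y=R\vt_x-p\ell_y$ we get
\[
(\ell_y-\tu)_t+p(\ell_y-\tu)=R\vt_x-p\tu+F_xu.
\]
By \eqref{coer} and Step 1, $\|\vt_x\|^2+\|p\|_\infty^2\le\Pi_0^C(1+D)$. Also $\|u\|+\|\tu\|\le CA$. Hence
\begin{equation}\label{s3}
\|\ell_y(t)-E(0,t)\ell_y(0)\|\le\Pi_0^C,\qquad\|\ell(t)\|_{H^1}+\int_0^t\|p_y\|^2\dt'\le\Pi_1^C.
\end{equation}

\emph{Step 4: the velocity.} With $\mathfrak D=\|(u_x)_y\|$, It\^o's formula gives
\[
\dd Y_1+2\mathfrak D^2\dt=\Big[2\int p_y(u_x)_y-\int u_x^3v+\sum_k\|f_k'(X)\|_v^2\Big]\dt+2\sqrt{1+Y_1}\,\dd\mathcal O.
\]
We have $Y_1=-\int u(u_x)_y\le CA\mathfrak D$. Since $u_x$ vanishes somewhere, $\|u_x\|_\infty\le\mathfrak D$ and $\|u_x\|_\infty^2\le2(\|\vr\|_\infty Y_1)^{1/2}\mathfrak D$. Therefore $\int|u_x|^3v\le\Pi_0^C\mathfrak D^{7/4}$, and the bracket is at most $\mathfrak D^2+C\|p_y\|^2+\Pi_0^C$. It\^o's formula for the concave function $\sqrt{1+Y_1}$ yields
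\begin{equation}\label{s4}
\sqrt{1+Y_1(t)}+\int_s^t\frac{\mathfrak D^2}{2\sqrt{1+Y_1}}\dt'\le\sqrt{1+Y_1(s)}+\Pi_1^C.
\end{equation}
In particular $Y_1(t)+\int_0^t(\mathfrak D^2+\|\sigma\|_\infty^2)\dt'\le\Pi_2^C$.

\emph{Step 5: the temperature from above.} Let $\mathcal J(\vt)=\int_\Theta^\vt\mathcal K(z)\,\dd z\ge0$. Then $1+\mathcal J(\vt)$ is comparable to $1+\vt^5$. Testing the temperature equation with $w$ and using \eqref{form} we find
\[
\frac{\dd}{\dd t}\int\mathcal J(\vt)+Y_2=\int\sigma u_xwv\le\frac12Y_2+C\|\sigma\|_\infty^2Y_1,
\]
so that
\begin{equation}\label{s5}
\int\mathcal J(\vt(t))+\frac12\int_s^tY_2\dt'\le\int\mathcal J(\vt(s))+\Pi_2^C.
\end{equation}
Testing with $w_t=\kappa\vt_t$ we find
\[
Y_2'+\int\kappa\vt_t^2\le\int\kappa\sigma^2u_y^2-\int q^2u_xv\le C\sqrt{1+Y_2}\,\|v\|_\infty\|\sigma\|_\infty^2Y_1+\|u_x\|_\infty Y_2,
\]
because $\kappa\le C(1+|w|)$. The factor $\|v\|_\infty\le\exp(\Pi_1^C)$ does not enter the exponent when Gronwall's lemma is applied to $\sqrt{1+Y_2}$. Consequently
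\begin{equation}\label{s6}
1+Y_2(t)+\int_s^t\|\vt_t\|^2\dt'\le\exp(\Pi_2^C)\,(1+Y_2(s)).
\end{equation}

\emph{Step 6: conclusion.} We have $\|\vt_y\|^2\le C\|v\|_\infty Y_2$ and $Y_2(0)\le e^{C\Lambda(U_0)}$. With $s=0$, the above estimates bound $\Lambda(U(t))$ on $[0,1\wedge T^*)$. Lemma \ref{local} gives $T^*>1$, and \eqref{u1} and \eqref{u5} follow.

Now choose $s_0\in[0,1/2]$ with $D(s_0)\le2A^2$. By \eqref{coer}, the quantities $\|1/\vt\|_\infty$, $Y_1$ and $\int\mathcal J(\vt)$ are at most $B^C$ at time $s_0$. Then \eqref{s2}--\eqref{s5} with $s=s_0$ give \eqref{u2}, \eqref{u3} and the bound on $\|\vt(1)\|_{L^5}$. They also give a time $s_1\in[1/2,1]$ with $Y_2(s_1)\le\Pi_2^C$. Estimate \eqref{s6} with $s=s_1$ completes \eqref{u4}.
\end{proof}

\subsection{Moments for large times}
By iteration, solutions are almost surely global. By Lemma \ref{local} they form a Markov process. Write $U_n=U(n)$, $W^n=W(n+\cdot)-W(n)$ and $L_n=L(U_n,W^n)$. Let $G_n,A_n,B_n$ be the quantities $G,A,B$ for the interval $[n,n+1]$.

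We call a sequence $(\xi_n)$ of functionals of $(U_0,W)$ \emph{tame} if for every $k\ge1$ there are $C,a$ with
\[
\|\xi_n\|_{L^k(\prst)}\le C\Big(1+\frac{\Lambda(U_0)^a}{1+n}\Big)\qquad\text{for all }n\ge0,\ U_0\in\cX.
\]
Sums and products of tame sequences are tame. We shall also use
\begin{equation}\label{conv}
\sum_{j=0}^n(1+n-j)^{-3}(1+j)^{-1}\le C(1+n)^{-1}.
\end{equation}

\begin{Proposition}\label{tame}
The sequence $(L_n)$ is tame.
\end{Proposition}

\begin{proof}
\emph{Step 1: the free energy.} Let $\fh_n=\sqrt{1+H(U_n)}$. We claim that
\begin{equation}\label{drift}
\fh_1^{4/3}\le\fh_0^{4/3}-c\,\fh_0^{5/6}+CG^{5/3}.
\end{equation}
Let $\ep>0$ be a small constant. If $G>\ep\fh_0^{1/2}$, then \eqref{drift} follows from $\fh_1\le\fh_0+G$.

Suppose that $G\le\ep\fh_0^{1/2}$. Then $\fh_0\ge\ep^{-2}$, $A\le2\fh_0$, and $|Z-\fh_0^2|\le3\ep\fh_0^{3/2}$ on $[0,1]$. If $\int_0^1D\dt\le\fh_0^{3/2}$, then $H\ge\fh_0^2/2$ on $[0,1]$. In that case \eqref{coerH} and \eqref{u1} give
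\[
\fh_0^2/2\le C(1+D)^{4/3}+C\fh_0^{4/3}\qquad\text{on }[1/2,1].
\]
So in any case $\int_0^1D\dt\ge c_1\fh_0^{3/2}$, where $c_1>0$ is independent of the small number $\ep$. Taking $\ep\le c_1/6$ we get $\fh_1^2\le\fh_0^2-c_1\fh_0^{3/2}/2$, which implies \eqref{drift}.

Since $5/3<2$, it follows from \eqref{gauss}, \eqref{drift} and the Markov property that
\[
\E\exp\big(k\fh_{n+1}^{4/3}\big)\le\tfrac12\E\exp\big(k\fh_n^{4/3}\big)+C_k\qquad\text{for every }k.
\]
Hence $(B_n)$ is tame, and by \eqref{u1} so is $(\|\vr(n)\|_\infty)$.

\emph{Step 2: the specific volume.} By \eqref{coer}, $P\ge R\exp(-C\sqrt{1+D})$. So for every $D_0>0$ there is $c>0$ with $P\ge c(1-D/D_0)$. By \eqref{Hbal},
\[
\int_s^tD\dt'\le H(s)+C(t-s)+\mathcal N_t-\mathcal N_s.
\]
Choose $D_0$ large and insert this in \eqref{kaz}. For integers $j<n$ and $s\in[j,j+1]$ we obtain, with a new constant $c>0$,
\[
\Gamma(s,n)\le\Psi_{j,n}-2c(n-j),
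\]
\[
\Psi_{j,n}=C\Big(A_j^2+A_n^2+\sup_{j\le t\le n}\big(\|\mathcal M_t-\mathcal M_j\|_\infty+|\mathcal N_t-\mathcal N_j|\big)\Big).
\]
Step 1 and the Burkholder--Davis--Gundy inequality give
\[
\|\Psi_{j,n}\|_{L^k(\prst)}\le C(n-j)^{1/2}\Big(1+\frac{\Lambda(U_0)^a}{1+j}\Big).
\]
Therefore, by \eqref{conv},
\[
T_n:=\sum_{j<n}\big(\Psi_{j,n}-c(n-j)\big)_+\le C\sum_{j<n}\Psi_{j,n}^8(n-j)^{-7}
\]
is tame. Moreover $\Gamma(s,n)\le T_n-c(n-s)$ for all $s\in[0,n]$. By \eqref{kaz} and \eqref{coer},
\[
0\le\log\|v(n)\|_\infty\le T_n+(\Lambda(U_0)-cn)_++C\sum_{j<n}e^{-c(n-j)}A_j^2,
\]
and the right-hand side is tame.

\emph{Step 3: the remaining quantities.} For $j\le n$ put $\Upsilon_{j,n}=\log\|v(j)\|_\infty+\log\|\vr(n)\|_\infty+T_n$. By \eqref{EGamma},
\[
E(j,n)\le\min\big\{1,e^{\Upsilon_{j,n}-c(n-j)}\big\}\le C(1+\Upsilon_{j,n})^3(1+n-j)^{-3}.
\]
We write
\[
\ell_y(n)=E(0,n)\ell_y(0)+\sum_{j=1}^nE(j,n)\big[\ell_y(j)-E(j-1,j)\ell_y(j-1)\big].
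\]
The norms of the brackets are tame by \eqref{u2}. H\"older's inequality and \eqref{conv} show that $(\|\ell_y(n)\|)$ is tame. Now \eqref{u2}, \eqref{u3} and \eqref{u4}, in this order, show that $(\Lambda(U_n))$ is tame. Estimate \eqref{u5} finishes the proof.
\end{proof}

\subsection{Accessibility of the equilibrium}
Let $U_*=(0,0,\Theta)$.

\begin{Lemma}\label{access}
There is $S_0$ with the following property. For all $S_1,\delta>0$ there are $T\in\mathbb N$ and $\pi_0>0$ such that
\[
\prst\big(\Lambda(U(T))\le S_0,\ \|U(T)-U_*\|\le\delta\big)\ge\pi_0\qquad\text{whenever }\Lambda(U_0)\le S_1.
\]
\end{Lemma}

\begin{proof}
Consider first $\omega=0$. Proposition \ref{tame} with $f_k=0$ gives a constant $S_0$, independent of $S_1$, such that $\Lambda(U(t))\le S_0-1$ for $t\ge t(S_1)$. It also gives $\Lambda(U(t))\le C(S_1)$ for all $t$. On the set $\{\Lambda\le C(S_1)\}$, the function $H$ is comparable to $\|U-U_*\|^2$, and $D\ge c(\|u\|^2+\|\vt-\Theta\|^2)$. Moreover
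\begin{align*}
\frac{\dd}{\dd t}\int\big[u(X-y)+v-1-\ell\big]&=\int\big[u^2+R\vt-p\big]\\
&=\int\Big[u^2-R\Theta\frac{(v-1)^2}v+R(\vt-\Theta)\frac{v-1}v\Big].
\end{align*}
Adding a small multiple of this identity to $H'=-D$ shows that $\|U(t)-U_*\|\to0$ exponentially, uniformly for $\Lambda(U_0)\le S_1$. Fix an integer $T\ge t(S_1)$ with $\|U(T)-U_*\|\le\delta/2$.

By repeated use of Lemma \ref{local}, the solution driven by $\omega$ is within $C(S_1,T)\|\omega\|_{C[0,T]}$ of the unforced one in $H^1$, provided $\|\omega\|_{C[0,T]}$ is small. Every ball around $\omega=0$ has positive Wiener measure.
\end{proof}

\section{The equation for differences}\label{sec:diff}

This section is deterministic. Let $\Omega$ be the space of continuous paths $[0,1]\to\R^K$ starting at $0$, with the uniform norm. We equip $\cX$ with the $L^2$-distance and put
\[
\cC_S=\{z\in\cX\times\Omega:\ L(z)\le S\}.
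\]
If $L=L(z)$ is finite, then $q_y=\vt_t-\sigma u_y$ and \eqref{kappa} give
\begin{equation}\label{strong}
\|v\|_{L^\infty L^\infty}+\|\ell\|_{H^1H^1}+\|q\|_{L^2H^1}+\|\tu\|_{\mathcal Y_1}+\|\vt\|_{\mathcal Y_1}\le e^{CL}.
\end{equation}
By weak compactness, lower semicontinuity and uniqueness, $\cC_S$ is compact. Along a convergent sequence in $\cC_S$ the solutions converge uniformly on $[0,1]^2$. By interpolation, $u_y$ and $\vt_y$ converge in $L^2L^\infty$.

Take $z=(U_0,\omega)$ and $\hat z=(\hat U_0,\hat\omega)$ with $\fL=L(z)+L(\hat z)<\infty$. Hats refer to the second solution. The function $F$ is always built from $\omega$, and we set
\[
F_j=\int_0^1(\partial_x^jF)(t,X+s(\hat X-X))\,\dd s,\qquad\bar\kappa=\int_0^1\kappa(\vt+s(\hat\vt-\vt))\,\dd s.
\]
Suppose that
\begin{equation}\label{shift}
\hat\omega(t)=\omega(t)+\int_0^t\eta\dt',\qquad\eta\in L^2(0,1;\R^K).
\end{equation}
Define $\zeta=(r,V,\tau)$ by
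\[
r=\hat v/v-1,\qquad V=\hat u-F(t,\hat X)-\tu,\qquad\tau=\hat\vt-\vt.
\]
The differences $\Xi=\hat X-X$, $e=\hat u_y/\hat v-u_y/v$ and $\Sigma=\hat\sigma-\sigma$ are linear in $\zeta$:
\begin{equation}\label{aux}
\Xi=\int_0^yvr,\qquad e=\frac{V_y}v-\big(\hat u_x-F_x(\hat X)\big)r+F_2\Xi,\qquad\Sigma=e-\frac{R\tau}v+\hat pr.
\end{equation}
Here $\hat u_x=\hat u_y/\hat v$. We also have $\hat u-u=V+F_1\Xi$. Subtracting the equations gives, for all $\chi\in H^1$,
\begin{equation}\label{lin}
\begin{aligned}
r_t&=(\hat v/v)\,e,\\
V_t&=\Sigma_y-F_x(X)(V+F_1\Xi)-\hat uF_2\Xi+\sum_k\eta_kf_k(\hat X),\qquad V|_{y=0,1}=0,\\
\int\tau_t\chi&=-\fa(\bar\kappa\tau,\chi)+\int\hat qr\chi_y+\int\big(\hat u_x\Sigma+\sigma e+\hat\sigma\hat u_xr\big)\chi v.
\end{aligned}
\end{equation}

\subsection{Stability}

\begin{Proposition}\label{stab}
There is a constant $m\ge1$ such that, under \eqref{shift} and with $\Delta=\|\hat U_0-U_0\|+\|\eta\|_{L^2}$,
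\[
\sup_{t\le1}\|\hat U-U\|\le\exp(\fL^m)\Delta,\qquad\sup_{t\le1}\|\hat U-U\|_\infty\le\exp(\fL^m)\Delta^{1/2}.
\]
Moreover $\lambda(z):=\min_{[0,1]^2}p\ge\exp(-\fL^m)$.
\end{Proposition}

\begin{proof}
The bound on $\lambda$ follows from the definition of $\Lambda$. The second estimate follows from the first by interpolation with \eqref{strong}. To prove the first, we work on an initial time interval on which $1/2\le\hat v/v\le2$. Put
\[
\fg=1+\|u_x\|_\infty+\|\hat u_x\|_\infty+\|p\|_\infty+\|\hat p\|_\infty+\|\hat q\|_v.
\]
By the definition of $L$ and \eqref{form}, the time integral of $\fg^2$ is at most $\fL^C$. Since $\|\Xi\|_\infty\le\|r\|_v$,
\[
\|e-V_x\|_v\le\fL^C\fg\|r\|_v,\qquad\|\Sigma-V_x\|_v\le\fL^C\fg\|r\|_v+R\fL^{1/2}\|\tau\|.
\]
Test the first equation in \eqref{lin} with $rv$ and the second with $V$. Using $\|\hat u\|_\infty\le\fg$ we get
\begin{equation}\label{rV}
\frac{\dd}{\dd t}\big(\|r\|_v^2+\|V\|^2\big)+\|V_x\|_v^2\le\fL^C\fg^2\big(\|r\|_v^2+\|V\|^2\big)+C\fL\|\tau\|^2+|\eta|^2.
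\end{equation}

For the temperature, let $\phi(t)\in H^1$ solve $\fa(\phi,\chi)=\int\tau\chi$ for all $\chi\in H^1$, and put $|\tau|_*^2=\fa(\phi,\phi)$. Then $-(\phi_x)_y=\tau$ and $\phi_x(0)=d\phi(0)$. Together with \eqref{form} this gives
\[
\|\phi\|_\infty\le C|\tau|_*\le C\|\tau\|,\qquad\|\phi_x\|_\infty\le C\|\tau\|,
\]
with constants independent of $v$. Since $\fa(\bar\kappa\tau,\phi)=\int\bar\kappa\tau^2$, the choice $\chi=\phi$ in \eqref{lin} yields
\begin{align*}
\frac{\dd}{\dd t}|\tau|_*^2&=2\int\tau_t\phi+\int\phi_x^2u_xv\\
&\le-2\underline\kappa\|\tau\|^2+C\fg\|r\|_v\|\tau\|+C\fg|\tau|_*\big(\|\Sigma\|_v+\|e\|_v+\fg\|r\|_v\big)+\fg|\tau|_*^2.
\end{align*}
Multiply this by $C_1\fL$, with $C_1$ a large constant, and add it to \eqref{rV}. For $\mathcal E=\|r\|_v^2+\|V\|^2+C_1\fL|\tau|_*^2$, Young's inequality gives
\[
\mathcal E'+\tfrac12\big(\|V_x\|_v^2+\|\tau\|^2\big)\le\fL^C\fg^2\mathcal E+|\eta|^2.
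\]
We apply Gronwall's lemma and only then use $v\le e^{\fL}$. The result is
\begin{equation}\label{weak}
\|r(t)\|^2+\|V(t)\|^2+\int_0^t\big(\|V_y\|^2+\|\tau\|^2\big)\dt'\le\exp(\fL^C)\Delta^2.
\end{equation}

Next take $\chi=\tau$. By \eqref{strong}, the norms $\|\bar\kappa_y\|$, $\|\hat u_x\|_v$ and $\|\sigma\|_v$ are at most $e^{C\fL}$ at all times. Using $\|\tau\|_\infty^2\le\|\tau\|^2+2\|\tau\|\|\tau_y\|$ and absorbing $\|\tau_y\|$, we get
\[
\frac{\dd}{\dd t}\|\tau\|^2\le e^{C\fL}\Big(\|\tau\|^2+\|V_y\|^2+\big(\fg^2+\|\hat q\|_\infty^2\big)\|r\|^2\Big).
\]
The time integral of the right-hand side is controlled by \eqref{weak} and \eqref{strong}, with no further use of Gronwall's lemma. Hence $\|\hat U-U\|\le\exp(\fL^C)\Delta$ as long as $1/2\le\hat v/v\le2$.

Finally, $\|\hat\ell-\ell\|_\infty^2\le C\fL\|\hat\ell-\ell\|$. If $\Delta\le\exp(-\fL^{C'})$ with $C'$ large, a continuity argument shows that $1/2\le\hat v/v\le2$ up to time $1$. For larger $\Delta$ the assertion follows from $\|\hat U-U\|\le C\fL$.
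\end{proof}

\subsection{The linear system}
For any $z,\hat z$ with $\fL<\infty$ we now regard \eqref{aux}--\eqref{lin} as a linear problem for an unknown $\zeta$, with arbitrary data $\zeta(0)\in\cH=L^2(0,1)^3$ and $\eta\in L^2$. Let $\cW=L^2\times H^1_0\times H^1$. Testing with $\xi=(a,b,c)\in\cW$, the problem reads
\[
\langle\zeta_t,\xi\rangle=\fb(\zeta,\xi)+\sum_k\eta_k\int f_k(\hat X)b,
\]
where
\begin{align*}
\fb(\zeta,\xi)=\int\Big[&\frac{\hat v}vea-\Sigma b_y-\big(F_x(X)(V+F_1\Xi)+\hat uF_2\Xi\big)b\\
&+\hat qrc_y+\big(\hat u_x\Sigma+\sigma e+\hat\sigma\hat u_xr\big)vc\Big]-\fa(\bar\kappa\tau,c).
\end{align*}
The principal part of $-\fb$ is $\int(V_yb_y+\bar\kappa\tau_yc_y)/v+d\sum_{y=0,1}\bar\kappa\tau c$. By \eqref{strong}, the terms with one derivative of $\zeta$ or $\xi$ have coefficients in $L^2L^\infty$, and those with none have coefficients in $L^1L^\infty$. In particular
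\begin{equation}\label{garding}
\fb(\zeta,\zeta)\le-c_1\|\zeta\|_\cW^2+\mathfrak m(t)\|\zeta\|^2,\qquad\fb\big(\zeta,(0,V,\tau)\big)\le\mathfrak m(t)\|\zeta\|^2,
\end{equation}
where $c_1>0$ and $\|\mathfrak m\|_{L^1(0,1)}$ are controlled by $\fL$. Galerkin's method gives a unique solution in $\mathcal V=C([0,1];\cH)\cap L^2(0,1;\cW)$, with time derivative in $L^2\cW^*+L^1\cH$. The same holds for the backward adjoint problem
\begin{equation}\label{adj}
\langle\xi_t,\zeta\rangle=-\fb(\zeta,\xi)\quad\text{for all }\zeta\in\cW,\qquad\xi(1)\in\cH\text{ given}.
\end{equation}

Let $\iota=\int_0^1e^{s(\hat\ell-\ell)}\dd s$, so that $\hat v/v-1=\iota(\hat\ell-\ell)$. Given $(\ell_0,V_0,\tau_0)\in\cH$ and $\eta$, solve the linear problem with $\zeta(0)=(\iota(0)\ell_0,V_0,\tau_0)$ and write
\[
(r/\iota,\ V+F_1\Xi,\ \tau)|_{t=1}=\mathsf J(\ell_0,V_0,\tau_0)+\mathsf A\eta.
\]
This defines bounded linear operators $\mathsf J=\mathsf J(z,\hat z)$ and $\mathsf A=\mathsf A(z,\hat z)$. Let $\mathsf P=\mathsf P(z,\hat z)$ be the orthogonal projection of $\cH$ onto the complement of $(v\iota,0,0)|_{t=1}$. Since $\int v\iota(\hat\ell-\ell)=\int(\hat v-v)=0$, under \eqref{shift} we have the exact identity
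\begin{equation}\label{exact}
\hat U(1)-U(1)=\mathsf P\big(\mathsf J(\hat U_0-U_0)+\mathsf A\eta\big).
\end{equation}

\begin{Lemma}\label{cont}
The operators $\mathsf J,\mathsf A,\mathsf P$ are norm continuous on $\cC_S\times\cC_S$ for every $S$.
\end{Lemma}

\begin{proof}
Along a convergent sequence the principal coefficients of $\fb$ converge uniformly, as do $\iota$, $F_j$ and $f_k(\hat X)$. The other coefficients converge in $L^2L^\infty$ and $L^1L^\infty$, respectively. Hence
\[
\int_0^1|(\fb_n-\fb)(\zeta,\xi)|\dt\le o(1)\|\zeta\|_{\mathcal V}\|\xi\|_{\mathcal V}.
\]
Let $\zeta_n,\zeta$ be the solutions corresponding to the same $(\ell_0,V_0,\tau_0,\eta)$ of norm one. Testing the equation for $\zeta_n-\zeta$ with $\zeta_n-\zeta$ and using \eqref{garding}, we get $\|\zeta_n-\zeta\|_{\mathcal V}=o(1)$, uniformly in the data.
\end{proof}

For the rest of this section $\hat z=z$. Then $\iota=1$, $\bar\kappa=\kappa(\vt)$, and \eqref{lin} is the linearised system.

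\begin{Lemma}\label{compact}
We have $\mathsf J(z,z)=\mathsf E+\mathsf K$, where $\|\mathsf E\|\le e^{-\lambda(z)}$ and $\mathsf K$ is compact.
\end{Lemma}

\begin{proof}
Put $\mathsf E(r,V,\tau)=(E(0,1)r,0,0)$. Take $\eta=0$ and a sequence of initial data tending weakly to $0$. We omit the index. The solutions are bounded in $\mathcal V$, and they tend weakly to $0$ in $L^2\cW$ and, at each time, in $\cH$. Hence $\Xi(1)\to0$ uniformly. By the Aubin--Lions lemma, $V,\tau\to0$ in $L^2L^2$. By \eqref{garding},
\[
\|(V,\tau)(1)\|^2\le\|(V,\tau)(s)\|^2+C\int_s^1\mathfrak m\dt.
\]
Average over $s\in(1-\ep,1)$, pass to the limit, and let $\ep\to0$. This shows that $(V,\tau)(1)\to0$ strongly.

The equation $r_t+pr=\Sigma+R\tau/v$ gives, with $I(t)=\int_0^t\Sigma\dt'$,
\[
r(1)-E(0,1)r(0)=I(1)+\int_0^1E(t,1)\Big(\frac{R\tau}v-pI\Big)\dt.
\]
By the equation for $V$, the function $I$ is bounded in $L^\infty H^1$. So $I(t)\to0$ in $L^2$ for each $t$, and the right-hand side tends to $0$ in $L^2$.
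\end{proof}

\subsection{Propagation of the noise}
Write $\partial^\delta g(t)=g(t+\delta)-g(t)$. Let $\Omega_*$ be the set of $\omega\in\Omega$ such that
\begin{equation}\label{QV}
\frac1\delta\int_0^T\phi\,\partial^\delta\omega_j\,\partial^\delta\omega_k\dt\to\mathbf 1_{j=k}\int_0^T\phi\dt\qquad\text{as }\delta=2^{-n}\to0
\end{equation}
for all $j,k$, all rational $T<1$ and all $\phi\in C[0,T]$. This set has full Wiener measure. Indeed, for $\phi=1$ the left-hand side has the right mean and variance $O(\delta)$, so the Borel--Cantelli lemma applies. General $\phi$ follow by approximation with step functions.

\begin{Proposition}\label{dense}
Let the noise be saturating, $L(z)<\infty$ and $\omega\in\Omega_*$. Then, at $(z,z)$, the range of $\mathsf P\mathsf A$ is dense in the range of $\mathsf P$.
\end{Proposition}

\begin{proof}
It suffices to show that a vector $\xi_1\in\cH$ orthogonal to the range of $\mathsf A$ is a multiple of $(v(1),0,0)$. Let $\mathsf T(r,V,\tau)=(r,V+F_1\Xi,\tau)$ at $t=1$, and let $\xi=(a,b,c)$ solve \eqref{adj} with $\xi(1)=\mathsf T^*\xi_1$. The operator $\mathsf T^*$ is invertible and fixes $(v(1),0,0)$. So we must show that $\xi(1)$ is a multiple of that vector.

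For smooth $g,h$ with $g(0)=g(1)=0$ put
\[
\mathbf e[g,h]=\big(0,\ g(X),\ h(X)v/R\big)\in L^\infty\cW\cap H^1(0,1;\cH).
\]
This perturbation changes the velocity by $g$ and the pressure by $h$. By duality,
\[
0=\langle\xi_1,\mathsf A\eta\rangle=\sum_k\int_0^1\eta_k\langle\xi,\mathbf e[f_k,0]\rangle\dt\qquad\text{for all }\eta.
\]
Hence $\langle\xi,\mathbf e[f_k,0]\rangle=0$ on $[0,1]$ for all $k$.

\emph{Step 1: a differential identity.} For $\zeta=\mathbf e[g,h]$ we have $\Xi=0$, $e=g'$ and $\Sigma=g'-h$. Here and below $g$, $h$ and their derivatives are evaluated at $X$. Therefore
\begin{align*}
\frac{\dd}{\dd t}\langle\xi,\mathbf e[g,h]\rangle={}&-\int g'a+\int\big(g'u+F_xg-(g''-h')v\big)b\\
&+\frac1R\int\big(h'uv+(\gamma h-2Rg')u_y+R^2\vt g'\big)c+\frac1R\fa\big(\kappa(\vt)hv,c\big).
\end{align*}
Substitute $u=\tu+F$ and $u_y=\tu_y+F_xv$, and collect the terms containing $F$. By \eqref{bracket} we obtain
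\begin{equation}\label{ident}
\frac{\dd}{\dd t}\langle\xi,\mathbf e[g,h]\rangle=\alpha+\sum_k\omega_k\beta_k,\qquad\beta_k=\big\langle\xi,\mathbf e[\mathsf L_{f_k}(g,h)]\big\rangle,
\end{equation}
where
\begin{align*}
\alpha={}&-\int g'a+\int\big(g'\tu-(g''-h')v\big)b\\
&+\frac1R\int\big(h'\tu v+(\gamma h-2Rg')\tu_y+R^2\vt g'\big)c+\frac1R\fa\big(\kappa(\vt)hv,c\big).
\end{align*}

\emph{Step 2: regularity in time.} Call a Banach space valued function $\psi$ \emph{regular} if, for every $T<1$, it is bounded on $(0,T)$ and $\int_0^T\|\partial^\delta\psi\|^2\dt=o(\delta)$. We claim that $\alpha$ and the $\beta_k$ are regular. They are functions of $(a,b,c,\ell,\tu,\vt)$ that are Lipschitz on bounded subsets of $L^1\times L^2\times(H^1)^4$. So it suffices to prove that these six arguments are regular in those spaces.

Elements of $\mathcal Y_1$ are regular in $H^1$. Indeed,
\[
\|\partial^\delta\psi\|_{L^2H^1}^2\le C\|\partial^\delta\psi\|_{L^2L^2}\|\partial^\delta\psi\|_{L^2H^2}=O(\delta)\,o(1).
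\]
This covers $\tu$ and $\vt$, while $\ell\in H^1(0,1;H^1)$.

Since $u_x,\sigma,q\in L^\infty L^2$, we have
\[
|\fb((r,V,0),\xi)|\le C(\|r\|_\infty+\|V\|_{H^1})\|\xi\|_\cW.
\]
Thus $a_t\in L^2L^1$ and $b_t\in L^2H^{-1}$. So $a$ is regular in $L^1$. As $b\in L^2H^1_0$, the same interpolation as above shows that $b$ is regular in $L^2$.

Finally, $c$ is a weak solution of the backward problem
\[
c_t+\kappa(\vt)(c_x)_y=Ru_xc-Rb_x\in L^2L^2,\qquad(c_x-dc)|_{y=0}=(c_x+dc)|_{y=1}=0.
\]
For almost every $t_1$ we have $c(t_1)\in H^1$. The substitution $\tilde c=e^{-dX(1-X)}c$ leads to a Neumann problem with leading coefficient $\kappa/v$ and lower order coefficients in $L^\infty L^2$. By \eqref{maxreg} and the inequality following it, this problem has a solution in $\mathcal Y_{t_1}$. Weak solutions are unique by the energy estimate, so $c\in\mathcal Y_{t_1}$. Hence $c$ is regular in $H^1$, and the claim is proved.

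\emph{Step 3: induction.} Suppose that $\langle\xi,\mathbf e[g,h]\rangle=0$ on $[0,1]$. By \eqref{ident},
\[
\sum_k\beta_k\,\partial^\delta\omega_k=-\partial^\delta\alpha-\sum_k\omega_k(\cdot+\delta)\,\partial^\delta\beta_k.
\]
The square of the right-hand side has integral $o(\delta)$ over $(0,T)$. The $\beta_k$ are continuous, so \eqref{QV} gives $\sum_k\int_0^T\beta_k^2\dt=0$. Thus $\langle\xi,\mathbf e[\mathsf L_{f_k}(g,h)]\rangle=0$ on $[0,1]$ for all $k$.

By induction $\langle\xi,\mathbf e[g,h]\rangle=0$ for all $(g,h)\in\mathcal S$. Since $\mathcal S$ is dense, $b=c=0$. Now \eqref{ident} gives $\int g'(X)a=0$ for every $g\in C_c^\infty(0,1)$, at almost every time and hence, by continuity, at $t=1$. In the Eulerian variable this says that $a(1)/v(1)$ is constant.
\end{proof}

\section{Asymptotic behaviour}\label{sec:asy}

Except in the proof of Theorem \ref{main}(a), the noise is saturating in this section. We denote the Wiener measure on $\Omega$ by $\mathbf W$, and $m$ is the constant of Proposition \ref{stab}.

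\subsection{Coupling over one time step}

\begin{Lemma}\label{step}
Let $S\ge1$ and $\ep\in(0,1)$, and let $\Omega_0\subset\Omega_*$ be compact. There are $\delta\in(0,1)$ and $C$ with the following property. For $U_0,\hat U_0\in\cX$ with $\Delta=\|\hat U_0-U_0\|\le\delta$ there is a map $\Phi:\Omega\to\Omega$, jointly measurable in $(U_0,\hat U_0,\omega)$, such that:
\begin{itemize}
\item[(i)] $\Phi_*\mathbf W\ll\mathbf W$ and $\|\Phi_*\mathbf W-\mathbf W\|_{\rm TV}\le C\Delta$;
\item[(ii)] if $z=(U_0,\omega)$, $\hat z=(\hat U_0,\Phi(\omega))$ and $\fL<\infty$, then $\|\hat U(1)-U(1)\|\le e^\chi\Delta$, where
\begin{equation}\label{chi}
\chi=-\exp(-\fL^m)+\ep+3\fL^m\,\mathbf 1\{\fL>S\text{ or }\omega\notin\Omega_0\}.
\end{equation}
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\mathcal D=\{z\in\cC_S:\omega\in\Omega_0\}$, a compact set. For a bounded operator $\mathsf Q:\cH\to L^2(0,1;\R^K)$ put
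\[
N_{\mathsf Q}(z,\hat z)=e^{\lambda(z)}\|\mathsf P(\mathsf J+\mathsf A\mathsf Q)\|.
\]
By Lemma \ref{cont} this function is continuous on every $\cC_{S'}\times\cC_{S'}$.

Let $z\in\mathcal D$. By Lemma \ref{compact} and Proposition \ref{dense}, there are finite rank operators $\mathsf Q$ that make $\|\mathsf P\mathsf K+\mathsf P\mathsf A\mathsf Q\|$ as small as we like. Hence $N_{\mathsf Q}(z,z)<e^{\ep/2}$ for some $\mathsf Q=\mathsf Q_z$. By compactness we may take all $\mathsf Q_z$ from a finite family. Put $C_*=1+\max\|\mathsf Q_z\|$ and $S'=S+C_*$. By uniform continuity there is $\rho>0$ such that
\begin{equation}\label{near}
N_{\mathsf Q_{z_0}}(z,\hat z)\le e^\ep\qquad\text{if }z_0\in\mathcal D\text{ and }z,\hat z\in\cC_{S'}\text{ are within }3\rho\text{ of }z_0.
\end{equation}
Here the distance on $\cX\times\Omega$ is the sum of the two distances. Let $\delta=\min\{1/2,\rho/C_*\}$.

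Partition $\cX$ into countably many Borel sets $\cX_i$ of diameter at most $\rho$. Cover $\{\|\omega\|_{C^{1/4}}\le S'\}$ by finitely many disjoint sets
\[
O_j=\{\omega:(\omega(1/n),\dots,\omega(n/n))\in I_j\},
\]
where the $I_j$ are cubes. If $n$ is large and the cubes are small, two paths in the same $O_j$ with $C^{1/4}$-norm at most $S'$ are within $\rho$ of each other. If $\cX_i\times O_j$ meets $\mathcal D$, pick a point $z_0$ of the intersection and let $\mathsf Q_{ij}=\mathsf Q_{z_0}$. Otherwise let $\mathsf Q_{ij}=0$. For $U_0\in\cX_i$ define
\[
\Phi(\omega)=\omega+\theta_j\quad\text{on }O_j,\qquad\theta_j(t)=\int_0^t\mathsf Q_{ij}(\hat U_0-U_0)\dt',
\]
and let $\Phi(\omega)=\omega$ outside $\bigcup_jO_j$.

The Cameron--Martin norm of $\theta_j$ is at most $C_*\Delta$. This gives absolute continuity. For measurable $\varphi$ with $|\varphi|\le1$,
\begin{align*}
|\E\varphi(\Phi(W))-\E\varphi(W)|\le{}&\sum_j\prst\big(\mathbf 1_{O_j}(W)\ne\mathbf 1_{O_j}(W+\theta_j)\big)\\
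&+\sum_j\big|\E(\varphi\mathbf 1_{O_j})(W+\theta_j)-\E(\varphi\mathbf 1_{O_j})(W)\big|.
\end{align*}
The first sum is $O(\Delta)$, because the $I_j$ are cubes and a non-degenerate Gaussian vector has a bounded density. The second is $O(\Delta)$ by the Cameron--Martin formula. This proves (i).

For (ii), suppose first that $\fL\le S'$ and that $z$ lies in a cell $\cX_i\times O_j$ meeting $\mathcal D$. This is the case whenever $\fL\le S$ and $\omega\in\Omega_0$. Then \eqref{exact} and \eqref{near} give the factor $e^{\ep-\lambda(z)}\le e^\chi$. In all other cases the indicator in \eqref{chi} equals one, and either $\Phi(\omega)=\omega$ or $C_*\le\fL$. Proposition \ref{stab} then gives the factor $\fL\exp(\fL^m)\le e^\chi$.
\end{proof}

Let $\varpi$ be the density of $\Phi_*\mathbf W$ with respect to $\mathbf W$. By the Cameron--Martin formula it is jointly measurable in all variables. Sample $W$ from $\mathbf W$ and set $\hat W=\Phi(W)$ with probability $\min\{1,1/\varpi(\Phi(W))\}$. Otherwise sample $\hat W$ from the normalisation of $(1-\varpi)_+\mathbf W$. Then $\hat W$ has law $\mathbf W$, and
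\begin{equation}\label{mismatch}
\prst\big(\hat W\ne\Phi(W)\big)\le C\Delta.
\end{equation}
For $\Delta>\delta$ set $\hat W=W$. Repeating this construction on consecutive unit intervals defines what we call the \emph{controlled coupling}. Each of its two components is a solution driven by a Brownian motion. We write $\Delta_n=\|\hat U_n-U_n\|$ and $\fL_n=L_n+\hat L_n$.

\subsection{Coupling of nearby states}

\begin{Lemma}\label{LLN}
There is $C_0\ge1$ such that for every $k$ there are $C,a$ with
\[
\prst\Big(\sum_{n<M}\fL_n^{2m}>C_0M\text{ for some }M\ge N\Big)\le C\big(\Lambda(U_0)+\Lambda(\hat U_0)\big)^aN^{-k}
\]
for all $N\ge1$ and every coupling of two solutions.
\end{Lemma}

\begin{proof}
It suffices to treat $\xi_n=L_n^{2m}$ for one solution. Let $(\mathfrak F_t)$ be the filtration of its Brownian motion, and let $j=\lceil M^{1/2}\rceil$. By the Markov property and Proposition \ref{tame},
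\[
\E[\xi_{n+j}|\mathfrak F_n]\le C_1\big(1+\Lambda(U_n)^{a_1}/j\big)
\]
with fixed constants $C_1,a_1$. Hence
\[
\sum_{n<M}\xi_n\le C_1M+\sum_{n<j}\xi_n+\frac{C_1}j\sum_{n<M}\Lambda(U_n)^{a_1}+\sum_{n<M}\big(\xi_{n+j}-\E[\xi_{n+j}|\mathfrak F_n]\big).
\]
Split the last sum according to the residue of $n$ modulo $j+1$. Each part is a sum of martingale differences. By Burkholder's inequality and Proposition \ref{tame}, the last three terms have $L^k(\prst)$-norm at most $C\Lambda(U_0)^aM^{3/4}$. They exceed $M$ with probability at most $C\Lambda(U_0)^{ak}M^{-k/4}$. Since $k$ is arbitrary, summation over $M\ge N$ gives the claim.
\end{proof}

Put $c_0=\frac12e^{-\sqrt{C_0}}$. Fix $S$ large and $\ep$ small so that
\begin{equation}\label{choice}
\ep+3\sqrt{C_0}\,\big(C_0S^{-2}+2\ep\big)^{1/2}\le c_0,
\end{equation}
and fix a compact set $\Omega_0\subset\Omega_*$ with $\mathbf W(\Omega_0)\ge1-\ep$. From now on the controlled coupling is built with these parameters.

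\begin{Proposition}\label{close}
There is $C_2$ with the following property. For every $k$ there are $C,a$ such that, if $N\in\mathbb N$ and $\Delta_0\le e^{-C_2N}$, the controlled coupling satisfies
\[
\prst\big(\Delta_n\le e^{-c_0n}\text{ for all }n\big)\ge1-C\big(\Lambda(U_0)+\Lambda(\hat U_0)\big)^aN^{-k}.
\]
\end{Proposition}

\begin{proof}
Let $\mathcal G$ be the event that for all $M\ge N$
\[
\sum_{n<M}\fL_n^{2m}\le C_0M\qquad\text{and}\qquad\#\{n<M:W^n\notin\Omega_0\}\le2\ep M.
\]
By Lemma \ref{LLN} and Hoeffding's inequality, $\prst(\mathcal G^c)$ obeys the required bound.

Let $\chi_n$ be given by \eqref{chi} with $\fL_n$ and $W^n$. On $\mathcal G$, for $M\ge N$, Jensen's inequality gives $\sum_{n<M}\exp(-\fL_n^m)\ge2c_0M$. The indicator in \eqref{chi} equals one for at most $(C_0S^{-2}+2\ep)M$ indices $n<M$. By the Cauchy--Schwarz inequality and \eqref{choice}, $\sum_{n<M}\chi_n\le-c_0M$. For $M<N$ this sum is at most $(1+3\sqrt{C_0})N$. So on $\mathcal G$
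\[
\sum_{n<M}\chi_n\le(2+3\sqrt{C_0})N-c_0M\qquad\text{for all }M\ge0.
\]

Let $C_2=3+3\sqrt{C_0}+|\log\delta|$. By Lemma \ref{step}(ii) and induction, on $\mathcal G$ we have
\begin{equation}\label{decay}
\Delta_n\le\delta e^{-N-c_0n}
\end{equation}
up to and including the first $n$ with $\hat W^n\ne\Phi(W^n)$. Whether \eqref{decay} holds at a given $n$ is determined by the past. By \eqref{mismatch}, the probability that for some $n$ both \eqref{decay} and $\hat W^n\ne\Phi(W^n)$ occur is at most $C\sum_ne^{-N-c_0n}\le Ce^{-N}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:end}
Let $\mathcal P_t$ be the transition semigroup. Unless stated otherwise, $\varphi$ is a function as in part (b).

\emph{Part (a).} Global existence and the moment bound follow from Lemma \ref{unit} and Proposition \ref{tame}. The measures $T^{-1}\int_0^T\mathcal P_t(U_*,\cdot)\dt$ are therefore tight on $(\cX,\|\cdot\|_\infty)$. Let $\nu$ be a limit point as $T\to\infty$. Since $\Lambda$ is lower semicontinuous, it has all moments under $\nu$.

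For $s\le1$, Proposition \ref{stab} with $\eta=0$ and the moment bounds for $L_0$ show that $\mathcal P_s\varphi$ is continuous on each compact set $\{\Lambda\le S'\}$. These sets carry all but a uniformly small part of the measures. By Tietze's extension theorem we may thus pass to the limit in the integrals of $\mathcal P_s\varphi$. This gives $\int\mathcal P_s\varphi\,\dd\nu=\int\varphi\,\dd\nu$, so $\nu$ is invariant.

\emph{Part (b).} We prove that
\begin{equation}\label{twopoint}
|\mathcal P_t\varphi(U_0)-\mathcal P_t\varphi(\hat U_0)|\le C\big(\Lambda(U_0)+\Lambda(\hat U_0)\big)^a(1+t)^{-k}.
\end{equation}
We may assume that $t$ is large. Let $N=\lfloor t\rfloor$ and $j=\lfloor\sqrt N/2\rfloor$.

An \emph{attempt} consists of $j$ steps with independent noises, followed by $j$ steps of the controlled coupling. It \emph{succeeds} if the distance at its end is at most $e^{-c_0j}$. Let $a_1$ be the exponent in part (a) for $k=1$. We claim that there is $\pi_1>0$ such that, for all large $j$, an attempt from two states with $\Lambda^{a_1}\le j$ succeeds with probability at least $\pi_1$.

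To see this, fix $N_0$ so large that the probability in Proposition \ref{close}, with $N_0$ in place of $N$, is at least $1/2$ when both states satisfy $\Lambda\le S_0$. By part (a) there is a constant $S_1$ such that each component satisfies $\Lambda\le S_1$ with probability at least $1/2$ at any given time in $[j/2,j]$. Apply Lemma \ref{access} with this $S_1$ and radius $\frac12e^{-C_2N_0}$ on the interval $[j-T,j]$. The claim follows for $j\ge2T$, with $\pi_1=\pi_0^2/8$.

Now make consecutive attempts, at most $j$ of them, and stop at the first success. This takes at most $2j^2\le N/2$ steps. Afterwards use the controlled coupling up to time $N$, and equal noises on $[N,N+1]$. At each step both noises have law $\mathbf W$ given the past. So this is a coupling of the two solutions.

Let $a_2$ be the exponent of Proposition \ref{close} for the power $2k+1$, and let $\theta=1/\max\{a_1,a_2,m\}$. We discard three events.
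\begin{itemize}
\item Some $n\le N$ has $\fL_n>j^\theta$. By Proposition \ref{tame} and Chebyshev's inequality with a high moment, the probability is bounded by the right-hand side of \eqref{twopoint}.
\item All $j$ attempts start from states with $\Lambda\le j^\theta$ and fail. The probability is at most $(1-\pi_1)^j$.
\item The first success ends in states with $\Lambda(U)+\Lambda(\hat U)\le j^\theta$, but $\Delta_N>e^{-c_0N/2}$. Apply Proposition \ref{close} at the time of success, with $\lfloor c_0j/C_2\rfloor$ in place of $N$. The probability is at most $Cj\cdot j^{-2k-1}\le CN^{-k}$.
\end{itemize}
Outside these events $\Delta_N\le e^{-c_0N/2}$ and $\fL_N^m\le j$. Proposition \ref{stab} then gives $\|\hat U(t)-U(t)\|_\infty\le e^{j-c_0N/4}$. This proves \eqref{twopoint}.

Integrating \eqref{twopoint} with respect to $\nu(\dd\hat U_0)$ gives the estimate in (b). If $\nu'$ is any invariant probability measure on $\cX$, dominated convergence gives
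\[
\int\varphi\,\dd\nu'=\int\mathcal P_t\varphi\,\dd\nu'\to\int\varphi\,\dd\nu,
\]
so $\nu'=\nu$. A strong solution is a measurable function of $(U(0),W)$, and it is stationary exactly when the law of $U(0)$ is invariant. Hence a stationary solution exists and its law is unique.

\emph{Part (c).} Let $\bar\varphi=\varphi-\int\varphi\,\dd\nu$. By the Markov property, (a) and (b),
\[
|\E[\bar\varphi(U(s))\bar\varphi(U(t))]|\le C(U_0)(1+|t-s|)^{-2}.
\]
Thus $T^{-1}\int_0^T\bar\varphi(U(t))\dt$ has second moment $O(1/T)$. It tends to $0$ almost surely along $T=n^2$, and hence along all $T$, because $\bar\varphi$ is bounded. On the separable metric space $(\cX,\|\cdot\|_\infty)$, weak convergence of probability measures is determined by countably many bounded Lipschitz functions. This gives (c). \qed

\end{document}
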